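\documentclass[11pt, letterpaper]{article}
\usepackage{amsmath, amssymb, amsthm, hyperref, fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\bits}{\{-1,1\}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\sr}{\mathrm{sr}}
\newcommand{\dc}{\mathrm{dc}}
\newcommand{\HP}{\mathrm{HP}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\UPPcc}{\mathbf{UPP}^{\mathrm{cc}}}

\title{Polynomials Determine the Sign-Rank of Multi-Index Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The dimension complexity, or sign-rank, of a concept class is the least number of real features in terms of which every concept is a halfspace. The usual features are low-degree monomials. We prove that no other choice does asymptotically better for any \emph{multi-index} class, meaning the class of all functions $x\mapsto\varphi(Ax+b)$ on $\R^n$, where $\varphi$ is a fixed sign function of $d<n$ real variables. If $\varphi$ has threshold degree $D$ away from its discontinuities, then the dimension complexity lies between $\binom{n-d+D}{D}$ and $\binom{n+D}{D}$. If no polynomial sign-represents $\varphi$, it is infinite. For example, the XOR of $k$ halfspaces has dimension complexity $(1+o(1))\,n^k/k!$.

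The theorem extends to arbitrary Boolean combinations of matrices of bounded sign-rank. It follows that the query hierarchy over constant-cost unbounded-error communication is infinite. There is a problem $f$ of sign-rank at most $3$ such that, for every Boolean function $F$, the number of constant-cost queries needed to compute $F(f,\dots,f)$ equals the parity decision tree depth of $F$.

The proof does not use Forster's method. It extracts polynomials from an arbitrary feature map by means of the multidimensional Szemer\'edi theorem and a functional equation.
\end{abstract}

\section{Introduction}

The \emph{sign-rank} $\sr(M)$ of a matrix $M$ with entries in $\bits$ is the smallest rank of a real matrix with the same signs. Its logarithm is, up to an additive constant, the cost of $M$ in the unbounded-error communication model $\UPPcc$~\cite{PS86}. When the rows of $M$ are the concepts of a class $\C$ and the columns are examples, the sign-rank is called the \emph{dimension complexity} $\dc(\C)$. It counts the features needed to reduce learning $\C$ to learning one halfspace.

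The standard way to bound $\dc(\C)$ from above is to write each concept as the sign of a low-degree polynomial and to use monomials as features. This is how DNF formulas are learned in~\cite{KS04} and intersections of majorities in~\cite{KOS04}. Features need not be polynomials, however, and other features can be far better. No polynomial sign-represents a quadrant of the plane, an obstruction that goes back to Minsky and Papert~\cite{MP69}. Yet on any finite set of points the quadrants $\{x_1>a,\ x_2>b\}$ need only three features, as one sees from $1-e^{\beta(a-x_1)}-e^{\beta(b-x_2)}$ with $\beta$ large.

Lower bounds on sign-rank have therefore lagged behind lower bounds on degree, and intersections have served as the test case. Bun, Mande, and Thaler~\cite{BMT19} proved that intersections of two majorities on $n$ bits have dimension complexity $n^{\Theta(\log n)}$, which shows that the features of~\cite{KOS04} are optimal up to a constant in the exponent. Bun and Juvekar~\cite{BJ26} recently proved a $2^{\Omega(n)}$ bound for intersections of two halfspaces in $\R^n$, and deduced that $\UPPcc$ is not closed under intersection.

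Both proofs use Forster's method~\cite{For02}. That method bounds the sign-rank of one matrix, and does not directly address representations by a Boolean combination of several. It also yields only constant bounds for Boolean combinations of a fixed number of halfspaces in a fixed dimension~\cite{HHPTZ22}.

\subsection{Our Results}

The quadrants above escape the polynomial obstruction because their directions are fixed in advance. Most geometric concept classes allow all directions, and this suggests a general question.

\begin{question}\label{q:main}
For a concept class that is closed under affine substitutions, can some feature map do significantly better than low-degree monomials?
\end{question}

We show that the answer is no. A \emph{link} in $d$ variables is a locally constant function $\varphi\colon\Omega\to\bits$ on a nonempty open set $\Omega\subseteq\R^d$. A classifier on $\R^d$ becomes a link when its decision boundary is deleted, and lower bounds for the link apply to the classifier. The \emph{threshold degree} $\deg_\pm(\varphi)$ is the least degree of a nonzero polynomial $P$ with $\varphi P\ge0$ on $\Omega$. It is $\infty$ if there is no such polynomial. The \emph{multi-index class} of $\varphi$ is
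\[
\C_n(\varphi)=\{\,x\mapsto\varphi(Ax+b)\;:\;A\in\R^{d\times n},\ b\in\R^d\,\}.
\]
Nothing is required of a representation at points where $Ax+b\notin\Omega$.

\begin{theorem}\label{thm:dc}
Let $\varphi$ be a link in $d$ variables, let $n>d$, and put $D=\deg_\pm(\varphi)$. If $D=\infty$, then $\dc(\C_n(\varphi))=\infty$. Otherwise
\[
\binom{n-d+D}{D}\;\le\;\dc(\C_n(\varphi))\;\le\;\binom{n+D}{D}.
\]
\end{theorem}

For a fixed link of finite degree, both sides are $(1+o(1))\,n^D/D!$. Thus monomials are optimal even in the leading constant.

The theorem is also informative when $d$ is large. Suppose a family of classes, one in each dimension, is closed under affine substitutions, and $r$ arbitrary features suffice on $\R^{2d}$. Taking $n=2d$ shows that at most $r$ \emph{monomials} suffice on $\R^d$, away from the decision boundaries.

\begin{corollary}\label{cor:examples}
\begin{enumerate}
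\item For fixed $k$, XORs of $k$ halfspaces in $\R^n$ have dimension complexity $(1+o(1))\,n^k/k!$.
\item For $n\ge2$, slabs $\{x:|\langle a,x\rangle+b|<1\}$ in $\R^n$ have dimension complexity between $\binom{n+1}{2}$ and $\binom{n+2}{2}$.
\item Intersections of two halfspaces in $\R^3$ have infinite dimension complexity.
\end{enumerate}
\end{corollary}

The first two classes have VC dimension only $O(n)$.

Theorem~\ref{thm:dc} is the one-matrix case of Theorem~\ref{thm:main}, which converts any Boolean combination of low sign-rank matrices into the same combination of polynomials. This lets us ask what happens beyond non-closure. If one query to a low sign-rank matrix cannot compute an intersection, might two queries compute every intersection?

Let $\HP$ be the point--half-plane problem on $\ell$-bit integers,
\[
\HP\big((a,b),(t,h)\big)=\sgn\big(h-at-b-\tfrac12\big).
\]
Its sign-rank is at most $3$. For $F\colon\bits^k\to\bits$, the problem $F\circ\HP$ applies $F$ to $k$ disjoint instances of $\HP$. A \emph{constant-cost query} reveals the entry, at the players' inputs, of an arbitrary sign matrix whose sign-rank is bounded independently of $\ell$. The bound may depend on $F$.

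\begin{theorem}\label{thm:hier}
For every $F\colon\bits^k\to\bits$, the least number of adaptive constant-cost queries that compute $F\circ\HP$ for all $\ell$ equals the parity decision tree depth of $F$. The least number of nonadaptive queries equals the least number of parities that determine $F$. In particular, the AND of $k$ copies of $\HP$ requires $k$ queries.
\end{theorem}

So the hierarchy is strict at every level. Its first level answers negatively the question of Hatami, Hatami, Pires, Tao, and Zhao~\cite{HHPTZ22}, raised again in~\cite{GHIS25,BJ26}, of whether the sign-rank of an intersection is bounded in terms of the sign-ranks of its parts. Bun and Juvekar~\cite{BJ26} also ask what happens for other combining functions $F$. Theorem~\ref{thm:hier} answers this completely in the constant-cost regime.

Some simple classes lie outside the entire hierarchy.

\begin{corollary}\label{cor:exp}
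Let $\varphi(y)=\sgn(y_2-e^{y_1})$. There are no constants $m,r$ such that every finite submatrix of $\C_3(\varphi)$ is a Boolean combination of $m$ matrices of sign-rank at most $r$.
\end{corollary}

\subsection{Our Techniques}

Take $n=d+1$ and write an example as $(t,h)\in\Z\times\Z^d$. We use finitely many values of $t$, which we call \emph{layers}, and only concepts of the form $\varphi((h-at-b)/\mu)$. This family looks the same after a translation, shear, or dilation of $h$. We may therefore pass to any homothetic subgrid of the grid of lines $h=at+b$ and still have the same problem.

Let $U$ be the span of the features, of dimension $r$. By the multidimensional Szemer\'edi theorem, a bounded function can be made nearly constant on each layer by passing to a subgrid. We do this for as many robustly independent members of $U$ as possible, after dividing by a common positive function $N$. Their limiting values span a real linear code $W$, with one coordinate per layer, of dimension at most $r$ and large minimum distance.

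Maximality then constrains the rest of $U$. For every nowhere-zero $p\in U$, the restriction of $p/N$ to almost every line is close to a codeword \emph{in relative error}. Relative error is essential, because $p$ may be arbitrarily small on the lines that matter.

In the limit we obtain a nonzero function whose restriction to every line lies in $W$. A classical differencing argument (cf.~\cite{KLR73}) shows that on each layer such a function is a polynomial in $h$, at least on each coset of a fixed lattice. This polynomial inherits the signs of $p$.

For general $n$, lines become flats of dimension $q=n-d$. Tilting the flat shows that a polynomial of degree $e$ forces $\dim W\ge\binom{q+e}{q}$, which gives the sharp count. The argument follows individual entries and never averages them, so it can follow several matrices at once.

\section{Preliminaries}

A partial sign matrix may have undefined entries, which impose no constraint. The sign-rank of an infinite matrix, and hence $\dc(\C)$, is the supremum over its finite submatrices. Our lower bounds therefore hold even if the features may depend on the finite submatrix.

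For $G\colon\bits^m\to\bits$ and sign matrices $M_1,\dots,M_m$, the matrix $G(M_1,\dots,M_m)$ is formed entrywise. The sign-rank of an entrywise product is at most the product of the sign-ranks.

We write $\|\cdot\|$ for the Euclidean norm. A subspace $W\subseteq\R^S$ has \emph{distance at least $\Delta$} if each of its nonzero vectors has at least $\Delta$ nonzero coordinates. For nonzero $v\in\R^S$, let
\[
\delta_W(v)=\min_{w\in W}\|v-w\|/\|v\|.
\]

The only deep result that we use is the following.

\begin{theorem}[Furstenberg and Katznelson~\cite{FK78}]\label{thm:FK}
Fix positive integers $a,j$ and a real $\varepsilon>0$. For all sufficiently large $R$, every subset of $\{-R,\dots,R\}^a$ of density at least $\varepsilon$ contains a set $b+\lambda\{-j,\dots,j\}^a$ with $b\in\Z^a$ and $\lambda$ a positive integer.
\end{theorem}

We also use two standard facts. The first follows from Newton's interpolation formula. Write $\partial_yf(h)=f(h+y)-f(h)$.

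\begin{claim}\label{cl:diff}
If $f\colon\Z^d\to\R$ satisfies $\partial_{y_1}\cdots\partial_{y_r}f=0$ for all $y_1,\dots,y_r\in\Z^d$, then $f$ is a polynomial of degree less than $r$.
\end{claim}

\begin{claim}\label{cl:lead}
Let $P_1,\dots,P_m$ be nonzero polynomials on $\R^k$. There are $Y_1,\dots,Y_k>0$ such that each function
\[
\sigma\mapsto\sgn P_i(\sigma_1Y_1,\dots,\sigma_kY_k),\qquad\sigma\in\bits^k,
\]
is a parity of at most $\deg P_i$ variables or the negation of one.
\end{claim}

\begin{proof}
Take an integer $b\ge2$ larger than all the degrees, and set $Y_j=z^{b^{j}}$. Distinct monomials then have distinct exponents of $z$. For large $z$, a single monomial of each $P_i$ dominates the sum of the others.
\end{proof}

\section{From Low Sign-Rank to Polynomials}

Fix a link $\varphi\colon\Omega\to\bits$ in $d$ variables and an integer $q\ge1$. Define a countable partial matrix $\Phi$ as follows. Its columns are pairs $(\tau,h)$ with $\tau\in\{1\}\times\Z^q$ and $h\in\Z^d$. Its rows are pairs $(L,\mu)$ with $L\in\Z^{d\times(q+1)}$ and $\mu$ a positive integer. Its entries are
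\[
\Phi_{(L,\mu),(\tau,h)}=\varphi\Big(\frac{h-L\tau}{\mu}\Big)
\]
whenever the argument lies in $\Omega$. Each row is the restriction of a concept in $\C_{q+d}(\varphi)$.

The following is our main technical result. We prove it in Section~\ref{s:proof}.

\begin{theorem}\label{thm:main}
Let $G\colon\bits^m\to\bits$, and let $r_1,\dots,r_m$ be positive integers. Suppose that every finite submatrix of $\Phi$ agrees on its defined entries with some $G(M_1,\dots,M_m)$, where $\sr(M_i)\le r_i$. Then there are nonzero polynomials $P_1,\dots,P_m$ on $\R^d$ such that
\begin{itemize}
\item $\binom{q+\deg P_i}{q}\le r_i$ for every $i$, and
\item $\varphi(y)=G(\sgn P_1(y),\dots,\sgn P_m(y))$ at every $y\in\Omega$ where no $P_i$ vanishes.
\end{itemize}
\end{theorem}

It is enough to verify the hypothesis with $G$ depending on the submatrix. There are finitely many choices of $G$, so one of them occurs infinitely often along an increasing exhaustion of $\Phi$, and that choice works for every finite submatrix.

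\begin{proof}[Proof of Theorem~\ref{thm:dc}]
Suppose $\dc(\C_n(\varphi))=r<\infty$. Apply Theorem~\ref{thm:main} with $q=n-d$, $m=1$, and $G$ the identity. It gives a nonzero $P$ with $\varphi P\ge0$ on $\Omega$ and $\binom{q+\deg P}{q}\le r$. Hence $D$ is finite and $\binom{q+D}{D}\le r$.

For the upper bound, take such a $P$ of degree $D$ and a finite submatrix. Perturb the offset $b$ of each concept so that the defined entries keep their values and $P(Ax+b)\ne0$ at every column $x$. The functions $x\mapsto P(Ax+b)$ sign-represent the rows and lie in a space of dimension $\binom{n+D}{D}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
On a finite set of points, halfspaces and slabs can be perturbed so that no point lies on a boundary. It therefore suffices to compute three threshold degrees.

The link $\sgn(y_1\cdots y_k)$ has degree exactly $k$ by Claim~\ref{cl:lead}. The link $\sgn(1-y^2)$ changes sign twice and has degree $2$. The link $\sgn y_1\wedge\sgn y_2$ has infinite degree by Claim~\ref{cl:lead}, because AND is neither a parity nor a negated parity.
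\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hier}]
A parity of some of the $k$ instances has sign-rank at most $3^k$. This gives both upper bounds.

For the lower bounds, take $q=1$ and $\varphi(y)=F(\sgn y_1,\dots,\sgn y_k)$, defined where no $y_j$ vanishes. Write $\tau=(1,t)$, and let $(b_j,a_j)$ be row $j$ of $L$. A defined entry of $\Phi$ equals $F$ applied to the values $\HP((a_j,b_j),(t,h_j))$. So every finite submatrix of $\Phi$ occurs in $F\circ\HP$ for large $\ell$, up to repeated rows and undefined entries.

Suppose $s$ adaptive queries of sign-rank at most $r$ suffice for all $\ell$. Pad the query tree to a complete tree with $m=2^s-1$ internal nodes, and let $G$ compute its output from the answers at all the nodes. By the remark after Theorem~\ref{thm:main}, we may fix one such $G$. The theorem and Claim~\ref{cl:lead} give
\[
F(\sigma)=G(\chi_1(\sigma),\dots,\chi_m(\sigma))\qquad\text{for all }\sigma\in\bits^k,
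\]
where each $\chi_i$ is a parity or a negated parity. This is a parity decision tree of depth $s$. The nonadaptive case is the same, with $m=s$.

Finally, the inputs reaching a leaf of a parity decision tree of depth less than $k$ never form a singleton. So the AND of $k$ bits needs depth $k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exp}]
Otherwise Theorem~\ref{thm:main} supplies polynomials $P_1,\dots,P_m$. Their product must vanish on the curve $y_2=e^{y_1}$, since $\varphi$ takes both values near each point of the curve. No nonzero polynomial vanishes on this curve.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{s:proof}

Let $r=\max_ir_i$. Set $s_m=\max\{2,r^q\}$ and $s_{i-1}=(r+2)^{r+1}s_i$ for $i=m,\dots,1$. We use only the \emph{layers}
\[
\T=\big\{(1,j,j^{r},\dots,j^{r^{q-1}})\;:\;1\le j\le s_0\big\}\subseteq\{1\}\times\Z^q.
\]
They have two properties.
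\begin{itemize}
\item[(T1)] No two layers are parallel. Hence there is an integer $Q\ge1$ such that, for all $\tau\ne\tau'$ in $\T$, some integer vector $a_{\tau,\tau'}$ satisfies $a_{\tau,\tau'}\cdot\tau=Q$ and $a_{\tau,\tau'}\cdot\tau'=0$.
\item[(T2)] A nonzero homogeneous polynomial of degree less than $r$ vanishes at fewer than $r^q$ layers. Indeed, its monomials become distinct powers of $j$, with exponents less than $r^q$.
\end{itemize}

We call a matrix $L\in\Z^{d\times(q+1)}$ a \emph{flat}. It meets layer $\tau$ at the single point $(\tau,L\tau)$. For a function $f$ on points, write
\[
f[L]=\big(f(\tau,L\tau)\big)_{\tau},
\]
and write $f[L]_S$ for its restriction to $S\subseteq\T$. Let $\Lambda(R)$ be the set of flats whose entries lie in $\{-R,\dots,R\}$.

For each $\nu\ge1$, consider the finite submatrix of $\Phi$ with rows $(L,\mu)$, where $L\in\Lambda(\nu)$ and $\mu\le\nu$, and with columns $(\tau,L\tau)$, where $\tau\in\T$ and $L\in\Lambda(\nu)$. Choose real matrices of ranks at most $r_i$ that sign-represent its matrices $M_i$, and let $U_{i,\nu}$ be their row spaces. Every row of these real matrices is nowhere zero.

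Almost all objects below are sequences indexed by $\nu$, and we usually suppress the index. For instance, $f\in U_i$ means that $f_\nu\in U_{i,\nu}$. Limits are taken as $\nu\to\infty$.

\begin{definition}
A \emph{window} is a sequence of grids of flats
\[
\Gamma_\nu=B_\nu+\lambda_\nu\Lambda(R_\nu)\subseteq\Lambda(\nu),
\]
defined for infinitely many $\nu$, where $\lambda_\nu$ is a positive integer and $R_\nu\to\infty$. A window $\Gamma'$ \emph{refines} $\Gamma$ if its indices are among those of $\Gamma$ and $\Gamma'_\nu\subseteq\Gamma_\nu$. For $v\in[-\infty,\infty]^S$, we say that $g\to v$ \emph{on} $\Gamma$ if $g_\nu[L]_S\to v$ uniformly over $L\in\Gamma_\nu$.
\end{definition}

Convergence on a window persists under refinement.

\begin{lemma}\label{lem:refine}
Let $\Gamma$ be a window, and let $E_\nu\subseteq\Gamma_\nu$ have density at least $\varepsilon>0$. Let $\chi_\nu$ map $\Gamma_\nu$ to a fixed compact metric space. Then there is a refinement with $\Gamma'_\nu\subseteq E_\nu$ on which $\chi_\nu$ converges uniformly to a constant.
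\end{lemma}

\begin{proof}
For each $j$, cover the space by finitely many sets of diameter less than $1/j$. The preimage in $E_\nu$ of one of them has density bounded below independently of $\nu$. By Theorem~\ref{thm:FK}, for a sufficiently large $\nu_j>\nu_{j-1}$ this preimage contains a homothetic copy of $\Lambda(j)$. These copies form a window. By compactness, the values of $\chi$ converge along a subsequence.
\end{proof}

\subsection{Almost Every Flat Carries a Codeword}

\begin{definition}
Let $U$ be a sequence of function spaces, $N$ a sequence of positive functions, $S\subseteq\T$ nonempty, and $W\subseteq\R^S$ a fixed subspace. The triple $(N,S,W)$ \emph{controls} $U$ on $\Gamma$ if, for every refinement $\Gamma'$, every nowhere-zero $f\in U$, and every $\varepsilon>0$,
\[
\Pr_{L\in\Gamma'_\nu}\Big[\delta_W\big((f/N)[L]_S\big)\ge\varepsilon\Big]\longrightarrow0 .
\]
\end{definition}

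Control also persists under refinement.

\begin{lemma}\label{lem:control}
Suppose $\dim U_\nu\le\rho\le r$ for all $\nu$. Let $S\subseteq\T$ have size $(r+2)^{r+1}\Delta$, where $\Delta$ is a positive integer. Then every window has a refinement on which $U$ is controlled by a triple $(N,S',W')$ such that $S'\subseteq S$, $\dim W'\le\rho$, and $W'$ has distance at least $\Delta$.
\end{lemma}

\begin{proof}
Put $\Delta_k=(r+2)^{r+1-k}\Delta$. A \emph{$k$-frame} on a window consists of a positive function $N$, functions $f_1,\dots,f_k\in U$, and vectors $w_1,\dots,w_k\in\R^S$ such that
\begin{itemize}
\item $f_j/N\to w_j$ on the window for each $j$, and
\item every nontrivial linear combination of $w_1,\dots,w_k$ has at least $\Delta_k$ nonzero coordinates.
\end{itemize}
The $w_j$ are independent, so the $f_j$ are eventually independent and $k\le\rho$. A $0$-frame exists, with $N=1$.

Choose a refinement carrying a $k$-frame with $k$ as large as possible. Let $W$ be the span of the $w_j$, and put $\Delta'=\Delta_{k+1}$. Then $\Delta'\ge\Delta$ and $\Delta_k=(r+2)\Delta'$. We first show that a failure of control produces a function with a sparse limit.

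\begin{claim}\label{cl:sparse}
Let $X\subseteq S$ have size at most $r\Delta'$. Suppose that $(N,S\setminus X,W|_{S\setminus X})$ does not control $U$ on some refinement $\Gamma$ of the chosen window. Then on a refinement of $\Gamma$ there is a $u\in U$ with $u/N\to z\in[-\infty,\infty]^S$, where the support of $z$ has fewer than $\Delta'$ elements and is not contained in $X$.
\end{claim}

\begin{proof}
Let $f$ witness the failure, and put $g=f/N$. Pass to a subsequence of the witnessing refinement on which the violating flats have density bounded below. Color each flat $L$ by a permutation of $S$ that sorts the absolute values in $g[L]_S$. Lemma~\ref{lem:refine} gives a refinement $B+\lambda\Lambda(R)$, an $\varepsilon>0$, and an ordering $\tau_1,\tau_2,\dots$ of $S$ such that every flat $L$ in it satisfies
\begin{equation}\label{eq:far}
\delta_{W|_{S\setminus X}}\big(g[L]_{S\setminus X}\big)\ge\varepsilon
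\end{equation}
and $|g(\tau_1,L\tau_1)|\ge|g(\tau_2,L\tau_2)|\ge\cdots$.

We next extend this ordering to points on different flats. Refine to $B+\lambda Q\Lambda(R')$, where $R'=\lfloor R/C\rfloor$ and $C$ is a large constant depending only on $\T$ and $Q$. Take $L,L'\in\Lambda(R')$ and layers $\tau\ne\tau'$. By (T1), the flat
\[
B+\lambda\big((L\tau)\,a_{\tau,\tau'}^{\mathsf T}+(L'\tau')\,a_{\tau',\tau}^{\mathsf T}\big)
\]
agrees with $B+\lambda QL$ on layer $\tau$ and with $B+\lambda QL'$ on layer $\tau'$. It lies in $B+\lambda\Lambda(R)$ if $C$ is large enough. So, among the points on flats of the new window, \emph{every} value of $|g|$ on an earlier layer is at least \emph{every} value on a later layer.

Rescale $f$ so that $|g|=1$ at one of these points on layer $\tau_{\Delta'+1}$. This does not affect~\eqref{eq:far}. Now $|g|\ge1$ on the first $\Delta'$ layers, and $|g|\le1$ on all layers after $\tau_{\Delta'+1}$. Apply Lemma~\ref{lem:refine} again so that $g\to v\in[-\infty,\infty]^S$. The vector $v$ has at least $\Delta'$ nonzero coordinates and at most $\Delta'+1$ infinite ones.

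Suppose that $v$ differs from every vector of $W$ in at least $\Delta'$ coordinates. Let $N'=N\cdot\max\{1,|g|\}$. Then, coordinatewise,
\[
\frac{f_j}{N'}\to\frac{w_j}{\max\{1,|v|\}},\qquad
\frac{f}{N'}\to\frac{v}{\max\{1,|v|\}},
\]
where the limits are $0$ and $\pm1$, respectively, at coordinates where $v=\pm\infty$. Consider a nontrivial combination of these limits with coefficients $c_1,\dots,c_k,c$, and let $w=\sum_jc_jw_j$.
\begin{itemize}
\item If $c=0$, its support is that of $w$ with the infinite coordinates of $v$ removed. This has size at least $\Delta_k-\Delta'-1\ge\Delta'$.
\item If $c\ne0$, its support is the set where $v\ne-w/c$. This has size at least $\Delta'$.
\end{itemize}
We have found a $(k+1)$-frame, contradicting maximality.

Hence some $w=\sum_jc_jw_j$ differs from $v$ in fewer than $\Delta'$ coordinates. Since $v$ has at least $\Delta'$ nonzero coordinates, $w\ne0$. Put $u=f-\sum_jc_jf_j$ and $z=v-w$, so that $u/N\to z$.

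If $z$ were supported in $X$, then $g[L]_{S\setminus X}$ would converge to $w|_{S\setminus X}$. This vector is nonzero because $\Delta_k>|X|$, so the convergence would contradict~\eqref{eq:far}.
\end{proof}

Start with $X=\emptyset$. As long as $(N,S\setminus X,W|_{S\setminus X})$ does not control $U$ on the current window, apply Claim~\ref{cl:sparse}, pass to the new refinement, and add the support of $z$ to $X$.

We check that $|X|\le r\Delta'$ after every step. If not, take a minimal subfamily of the supports found so far that covers $X$. It has more than $r$ members, since each has fewer than $\Delta'$ elements. By minimality, each member contains a layer that lies in no other member. Evaluate the corresponding functions $u/N$ at these layers along one flat of the current window. In the resulting square matrix, the off-diagonal entries tend to $0$ and the diagonal entries stay bounded away from $0$. The matrix is eventually nonsingular, contradicting $\dim U_\nu\le r$.

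The set $X$ grows at each step, so the process stops. At that point $(N,S\setminus X,W|_{S\setminus X})$ controls $U$. The restricted code has dimension at most $\rho$ and distance at least $\Delta_k-r\Delta'=2\Delta'\ge\Delta$.
\end{proof}

\subsection{From Codewords to Polynomials}

In the next lemma, convergence is pointwise. Each fixed point need only lie in the domain of $g_\nu$ for all large $\nu$.

\begin{lemma}\label{lem:poly}
Let $S\subseteq\T$. Let $W\subseteq\R^S$ have dimension at most $\rho\le r$ and distance at least $\Delta\ge\max\{2,r^q\}$. Let $g_\nu$ be nowhere-zero functions on $S\times\Z^d$ with $\delta_W(g_\nu[L])\to0$ for each fixed flat $L$.

Then there are a subsequence, scalars $c_\nu>0$, a flat $L^*$, a set $S^*\subseteq S$ of size $\Delta$, and nonzero polynomials $P_\tau$ for $\tau\in S^*$, such that $\binom{q+\deg P_\tau}{q}\le\rho$ and
\[
g_\nu(\tau,L^*\tau+Qh)/c_\nu\longrightarrow P_\tau(h)\qquad\text{for all }\tau\in S^*,\ h\in\Z^d.
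\]
\end{lemma}

\begin{proof}
\emph{Step 1: a nonzero limit exists.}
The space $W$ contains no coordinate vector, and $\delta_W$ is continuous and invariant under scaling. So there are $\varepsilon,C_1>0$ such that
\begin{equation}\label{eq:twice}
\delta_W(v)\le\varepsilon\quad\Longrightarrow\quad|v_\tau|\le C_1\max_{\tau'\ne\tau}|v_{\tau'}|\quad\text{for every }\tau\in S.
\end{equation}

Define the \emph{height} of a point $(\tau,h)$ to be $\|h\|/\|\tau\|$. The real matrix $h\tau^{\mathsf T}/\|\tau\|^2$ maps $\tau$ to $h$. Round its last $q$ columns to integers, and adjust its first column to restore this property. Since the first coordinate of $\tau$ is $1$, the result is a flat $L$ through $(\tau,h)$, at bounded distance from the real matrix.

By (T1), the cosines of the angles between distinct layers have absolute value at most some $\gamma<1$. Thus, for a constant $C_2$ independent of $h$,
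\[
\frac{\|L\tau'\|}{\|\tau'\|}\le\gamma\,\frac{\|h\|}{\|\tau\|}+C_2\qquad\text{for all }\tau'\ne\tau .
\]
Put $H_0=(C_2+1)/(1-\gamma)$. Every point of height greater than $H_0$ therefore lies on a flat whose other points are all lower by at least $1$.

Let $c_\nu$ be the maximum of $|g_\nu|$ over the finitely many points of height at most $H_0$. Using~\eqref{eq:twice} and induction on $j$, the sequence $g_\nu/c_\nu$ is bounded at each point of height at most $H_0+j$. Along a diagonal subsequence it converges pointwise to a function $\hat g\colon S\times\Z^d\to\R$. The choice of $c_\nu$ ensures that $\hat g\ne0$, and the hypothesis gives $\hat g[L]\in W$ for every flat $L$.

Choose $L^*$ with $\hat g[L^*]\ne0$, and define $P_\tau(h)=\hat g(\tau,L^*\tau+Qh)$ for all $\tau\in S$.

\smallskip
\emph{Step 2: each $P_\tau$ is a polynomial.}
Fix $\tau$. A vector of $W$ that vanishes outside $\tau$ is zero, so on $W$ the coordinate $\tau$ is a linear combination of the other coordinates. At most $\dim W\le r$ of them are needed. Hence there are layers $\tau_1,\dots,\tau_k\ne\tau$, with $k\le r$, and reals $\beta_j$ such that
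\[
\hat g(\tau,L\tau)=\sum_{j=1}^k\beta_j\,\hat g(\tau_j,L\tau_j)\qquad\text{for every flat }L.
\]
For $y_j\in\Z^d$, adding $y_ja_{\tau,\tau_j}^{\mathsf T}$ to $L$ leaves $L\tau_j$ unchanged and adds $Qy_j$ to $L\tau$. Taking differences in these $k$ directions eliminates the right side and leaves
\[
\partial_{Qy_1}\cdots\partial_{Qy_k}\,\hat g(\tau,\cdot)=0 .
\]
By Claim~\ref{cl:diff}, $P_\tau$ is a polynomial of degree less than $r$.

\smallskip
\emph{Step 3: the degree bound.}
Let $e<r$ be the largest degree among the nonzero $P_\tau$, and let $H_\tau$ be the homogeneous part of $P_\tau$ of degree $e$. The polynomial map $L\mapsto(P_\tau(L\tau))_\tau$ equals $\hat g[L^*+QL]$ at integer matrices, so it takes values in $W$ there. It therefore takes values in $W$ at all real matrices. The same holds for its homogeneous part $L\mapsto(H_\tau(L\tau))_\tau$.

Choose $y\in\R^d$ such that some $H_\tau(y)$ is nonzero. Substituting $L=ya^{\mathsf T}$ shows that
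\[
\big(H_\tau(y)\,(a\cdot\tau)^e\big)_\tau\in W\qquad\text{for all }a\in\R^{q+1}.
\]
The $e$th powers of linear forms span all homogeneous polynomials of degree $e$. So
\begin{equation}\label{eq:embed}
\psi\longmapsto\big(H_\tau(y)\,\psi(\tau)\big)_\tau
\end{equation}
maps the homogeneous polynomials of degree $e$ in $q+1$ variables linearly into $W$.

Taking $\psi$ to be the $e$th power of the first variable shows that $(H_\tau(y))_\tau$ is a nonzero vector of $W$. Its support has at least $\Delta\ge r^q$ layers, so~\eqref{eq:embed} is injective by (T2). Thus $\binom{q+e}{q}\le\dim W\le\rho$. Let $S^*$ consist of any $\Delta$ layers in that support.
\end{proof}

\subsection{Completing the Proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with the window $\Lambda(\nu)$. For each $i\le m$ and each $S\subseteq\T$ of size $s_{i-1}$ in turn, apply Lemma~\ref{lem:control} to $U_i$ with $\rho=r_i$ and $\Delta=s_i$. After finitely many refinements we have one window $B+\lambda\Lambda(R)$ on which every pair $(i,S)$ has a controlling triple.

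\smallskip
\emph{Choosing a row.}
Fix a positive integer $K$. Put $\kappa=\lfloor\sqrt R\rfloor$ and $\mu=K\kappa\lambda$. For large $\nu$ we have $\mu\le\lambda R\le\nu$, so $(B,\mu)$ is a row of the $\nu$th submatrix. Let $p_i\in U_i$ be the corresponding rows of the real matrices.

Let $R'=\lfloor\sqrt\kappa\rfloor$. For each fixed flat $L$, the grids $B+\lambda\kappa L+\lambda\Lambda(R')$ eventually refine our window. Let $J$ be uniform in $\Lambda(R')$. For each of the triples $(N,S',W)$ chosen for $U_i$, control gives
\begin{equation}\label{eq:good}
\delta_W\big((p_i/N)[B+\lambda J+\lambda\kappa L]_{S'}\big)\longrightarrow0
\end{equation}
in probability. There are finitely many triples and countably many $L$. By a union bound and diagonalization, we can fix a sequence $J=J_\nu$ for which~\eqref{eq:good} holds for all of them.

Define
\[
\pi(\tau,h)=(\tau,\ B\tau+\lambda J\tau+\lambda\kappa h).
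\]
By~\eqref{eq:good}, each function $(p_i/N)\circ\pi$ satisfies the hypothesis of Lemma~\ref{lem:poly} on $S'$. The argument of $\varphi$ in row $(B,\mu)$ and column $\pi(\tau,h)$ is $h/K+J\tau/(K\kappa)$, which tends to $h/K$. Since $\varphi$ is locally constant, whenever $h/K\in\Omega$ we eventually have
\begin{equation}\label{eq:signs}
\varphi(h/K)=G\big(\sgn p_1(\pi(\tau,h)),\dots,\sgn p_m(\pi(\tau,h))\big).
\end{equation}

\smallskip
\emph{Finding a common layer and lattice.}
We construct nested sets $S_i$ of size $s_i$ and flats $L_i$, passing to subsequences as we go, with the following property. For each $j\le i$ and $\tau\in S_i$ there is a nonzero polynomial $P_{j,\tau}$, with $\binom{q+\deg P_{j,\tau}}{q}\le r_j$, such that eventually
\[
\sgn p_j(\pi(\tau,h))=\sgn P_{j,\tau}(h)
\]
for each fixed $h\in L_i\tau+Q^i\Z^d$ with $P_{j,\tau}(h)\ne0$.

Start with $S_0=\T$ and $L_0=0$. At step $i$, take the triple $(N,S',W)$ chosen for $(i,S_{i-1})$. Apply Lemma~\ref{lem:poly} to
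\[
(\tau,h)\longmapsto(p_i/N)\big(\pi(\tau,L_{i-1}\tau+Q^{i-1}h)\big).
\]
Its hypothesis for a flat $L$ is~\eqref{eq:good} for the flat $L_{i-1}+Q^{i-1}L$. Set $S_i=S^*$ and $L_i=L_{i-1}+Q^{i-1}L^*$. Since $N$ and $c_\nu$ are positive, an affine change of variable in $P_\tau$ gives the required $P_{i,\tau}$. The property persists for $j<i$, because both the set of layers and the lattices have only shrunk.

Now fix any $\tau\in S_m$ and put $P_i^{(K)}(y)=P_{i,\tau}(Ky)$. By~\eqref{eq:signs},
\begin{equation}\label{eq:lattice}
\varphi(y)=G\big(\sgn P^{(K)}_1(y),\dots,\sgn P^{(K)}_m(y)\big)
\end{equation}
at every point $y\in\Omega$ of the translated lattice $Y_K=(L_m\tau+Q^m\Z^d)/K$ where no $P_i^{(K)}$ vanishes.

\smallskip
\emph{Letting the mesh tend to zero.}
Scale each $P_i^{(K)}$ by a positive number so that its coefficient vector has norm $1$. The degrees are bounded, so along a subsequence of $K\to\infty$ these polynomials converge to nonzero polynomials $P_i$. The limits satisfy the same degree bounds.

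Let $y\in\Omega$ be a point where no $P_i$ vanishes. Since $Q$ and $m$ do not depend on $K$, there are points $y_K\in Y_K$ tending to $y$. For large $K$ in the subsequence, we have $\varphi(y_K)=\varphi(y)$ and $\sgn P_i^{(K)}(y_K)=\sgn P_i(y)$ for every $i$. Equation~\eqref{eq:lattice} at $y_K$ completes the proof.
\end{proof}

\section{Conclusion}

For multi-index classes, arbitrary feature maps are asymptotically no more efficient than monomials. Boolean combinations of feature maps are likewise no more expressive than the same combinations of polynomial inequalities. This determines the dimension complexity of every such class up to a factor $1+o(1)$, and separates all levels of the constant-cost query hierarchy.

Two limitations remain. First, the proof gives no useful bound on the size of the finite matrices that witness the lower bounds. It does not separate the corresponding hierarchy at polylogarithmic cost, and we do not know an explicit function that is not the intersection of two functions in $\UPPcc$. Second, our results concern exact representations. They leave open the question of~\cite{BMT19} of whether statistical query algorithms can learn intersections of two majorities in polynomial time.

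\appendix

\section{Other Related Work}

Razborov and Sherstov~\cite{RS10} transfer threshold degree bounds to sign-rank when the bound has a smooth dual witness. Bun, Mande, and Thaler~\cite{BMT19} construct such a witness for Sherstov's degree bound on intersections~\cite{She13}, and Bun and Juvekar~\cite{BJ26} use spherical averaging for a similar purpose. These methods give strong bounds in terms of the input length, which ours does not. Topological methods offer another route past Forster's method, notably for Gap Hamming Distance~\cite{FHV26}. Alman, Patel, and Servedio~\cite{APS26} learn functions of few halfspaces in subexponential time without an exact feature map.

Several ingredients of our proof have precedents. Ramsey arguments have been used to regularize oracle queries in constant-cost randomized communication~\cite{FHHH24}. Step~2 of Lemma~\ref{lem:poly} is the differencing argument familiar from the Darmois--Skitovich theorem~\cite{KLR73}. The dominant-term argument in Claim~\ref{cl:lead} is classical, and a version for the quadrant appears in~\cite{BJ26}.

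\section{The Extra Dimension Is Necessary}

The hypothesis $n>d$ in Theorem~\ref{thm:dc} cannot be dropped. Intersections of two half-planes have a link of infinite threshold degree, but their dimension complexity in $\R^2$ is at most $12$.

Fix finitely many points $(t,h)$ and finitely many concepts. After a perturbation, the two lines of each concept are nonvertical, avoid all the points, and cross at an abscissa $t_0$ shared by no point. On either side of $t=t_0$, the concept is empty, agrees with one half-plane, or is the region between the two lines. It is thus sign-represented by a polynomial $P_-$ on the left and a polynomial $P_+$ on the right, each of degree at most $2$.

For a sufficiently large $\beta$, common to all the concepts, the function
\[
e^{\beta(t-t_0)}P_+(t,h)+e^{-\beta(t-t_0)}P_-(t,h)
\]
sign-represents the concept on the given points. It lies in the span of the $12$ products of $e^{\pm\beta t}$ with monomials of degree at most $2$.

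\end{document}
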